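\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\bo}{\hspace*{\fill}$\Box$\medskip}
\begin{document}
\title{The components of the Severi varieties\\ of general rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the plane blown up at any number of very general points, and let $\beta$ be a class with $-K_X\cdot\beta\ge 12g+6$. We show that the Severi variety of curves of class $\beta$ and genus $g$ has at most one component, apart from components consisting of covers of a fixed curve of genus at least two. In particular, the spaces of rational and of elliptic curves are irreducible in this range. The position of the points matters: we also prove the conjecture of Greer, Helfer and Sheridan that rational elliptic surfaces have reducible Severi curves.
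\end{abstract}

\subsection*{Introduction}

Let $X$ be the blow-up of the complex projective plane at $n$ very general points, and let $\beta=dH-\sum m_iE_i$ be a divisor class. Write $k=-K_X\cdot\beta=3d-\sum m_i$. The Severi variety $V_{g,\beta}$ is the closure in $|\beta|$ of the set of integral curves of geometric genus $g$. If $k>0$, its components have dimension $k+g-1$. The Severi problem asks whether there is only one.

Harris \cite{Ha} solved the problem for $n=0$. Testa \cite{Te} solved it for $g=0$ and $n\le 8$; see \cite{BLRT} for special del Pezzo surfaces and for positive characteristic. For arbitrary $n$, Greuel, Lossen and Shustin \cite{GLS} prove irreducibility when the curves have few nodes. Testa's method breaks a curve into curves of anticanonical degree at most three and examines the finitely many classes that remain. For $n\ge9$ infinitely many classes remain, even up to Cremona transformations.

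Call a component of $V_{g,\beta}$ \emph{exceptional} if the normalization of its general member maps onto a fixed curve of genus at least two. Our main result, Theorem \ref{main}, holds for every $n$:
\begin{quote}
\emph{If $k\ge 12g+6$, then $V_{g,\beta}$ has at most one component which is not exceptional. If moreover $g\le1$ or $n\le9$, then $V_{g,\beta}$ is irreducible or empty.}
\end{quote}
Rational curves exist only for $k\ge1$, so in genus zero only $1\le k\le5$ is left open. We do not know whether exceptional components occur for $n\ge 10$, nor whether the term $12g$ is needed. On a rational elliptic surface, irreducibility fails in genus zero for every $k\ge2$ (Proposition \ref{ell}). The case $k=2$ is Conjecture 1.2 of \cite{GHS}.

To treat genus zero we put the points on a smooth cubic and move them until a rational curve disjoint from the cubic appears. By induction on $\beta^2$, at most one family can shed a given $(-2)$-curve (Section 3). It remains to show that all families shed the same one. For this we break off a rigid curve and shrink it, by handing the curves that it sheds to the rest of the configuration. An intersection computation and a Diophantine estimate (Section 4) show that this process does not get stuck. In higher genus we degenerate the source to a nodal rational curve and show that the maps do not all collapse (Section 6).

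Several ideas are borrowed. Breaking curves and sliding the pieces is the method of \cite{Te}. The specialization to a cubic is used in \cite{GP}, where it is credited to Koll\'ar and to Caporaso and Harris. Limits containing a $(-2)$-curve appear in \cite{AB}. The use of covers and foliations to analyse families of curves follows \cite{LT} and \cite{LRT}, and the count in Lemma \ref{core} resembles those of \cite{LP}. Reduction to genus zero is the strategy of \cite{Ha}.

\tableofcontents

\section{Rational Curves on Anticanonical Surfaces}

\subsection{The Surfaces}

Fix a smooth plane cubic $E$, with a flex as origin, and let $B=E^n$. Blowing up successively $n$ points on the strict transform of $E$ gives a smooth projective family $\cY\to B$, in which $E$ is anticanonical. Let $Y$ be its geometric generic fibre. We call $k(\beta)=\beta\cdot E$ the \emph{degree} of $\beta$, and $d=\beta\cdot H$ its \emph{plane degree}. On every fibre, a curve other than $E$ has degree $\ge0$, with equality only if its class is trivial on $E$. On $Y$ there are no curves of degree zero other than possibly $E$.

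The simple roots are $\alpha_0=H-E_1-E_2-E_3$ and $\alpha_i=E_i-E_{i+1}$. Their reflections generate the Weyl group $W$. A class is \emph{reduced} if it is non-negative on $E_n$ and on the simple roots. Equivalently, it is a non-negative integral combination of the \emph{generators}
$$H,\quad F=H-E_1,\quad Q=2H-E_1-E_2,\quad K_i=3H-E_1-\dots-E_i\quad(3\le i\le n).$$
Hence a reduced class is non-negative on every curve other than $E$, on every fibre. A reduced class of positive degree has non-negative square, and square zero only if it is a multiple of $F$.

The elements of $W$ are realized by changes of the blow-down $Y\to\bP^2$, and the new points are again generic on $E$ (see \cite{Hb}). Let $\cN$ be the set of classes of positive degree that are non-negative on all $(-1)$-curves of $Y$. By Cremona reduction, these are the $W$-translates of the reduced classes of positive degree. They are nef. A \emph{conic} is a $W$-translate of $F$.

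For $k=k(\beta)\ge1$, let $M(Y,\beta)\subset\overline{\mathcal M}_{0,0}(Y,\beta)$ be the closure of the set of maps from $\bP^1$ that are birational onto their image. A \emph{family} is an irreducible component of such a space, and we use the same symbol for a family and for its class. A family is \emph{rigid} if $k=1$ and \emph{free} if $k\ge2$. We use the following standard facts on all the fibres of $\cY$ (see \cite{CH}, \cite{GP}).
\begin{enumerate}
\item[(D1)] A family has dimension $k-1$. A general member of a free family is an immersion, avoids any given finite set, and is transverse to any given curve. Moreover $\beta^2\ge k-2$.
\item[(D2)] The space of stable maps has dimension at least $k-1$ everywhere, and it is a local complete intersection where equality holds. So a stable map that is birational onto its image, and has only components of positive degree, lies in a family.
\item[(D3)] Only finitely many birational maps from $\bP^1$ of a given class are obstructed.
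\item[(D4)] A transverse union of free immersed curves and of pairwise non-adjacent copies of a $(-2)$-curve, with at least one free component, is unobstructed. It deforms with the surface.
\end{enumerate}
By (D1), the cycles of stable maps of degree $k\ge2$ move in at most $k-1$ dimensions. If they move in $k-1$ dimensions, the general one is a general member of a family plus curves of degree zero. If they move in $k-2>0$ dimensions, the part of positive degree is either an integral curve or a general pair of members of two families.

\subsection{Walls}

Assume $n\ge9$. A \emph{degeneration} is the pull-back of $\cY$ to the spectrum $T$ of a discrete valuation ring which lies over the generic point of a prime divisor of $B$, in a finite extension of the function field. We enlarge $T$ so that its residue field is algebraically closed and all the families under discussion are defined over its generic point. Let $Y_0$ be the special fibre.

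The classes on $Y_0$ that are trivial on $E$ form a group of rank at most one. So the rational curves of degree zero on $Y_0$, if any, have classes that are positive multiples of one primitive class $\rho$. We call $\rho$ the \emph{wall} of the degeneration. It is \emph{imaginary} if $\rho^2\ge0$. Otherwise it is \emph{real}. In that case the only such curve is a $(-2)$-curve $R$, and its class $\alpha=\rho$ is a $W$-translate of a simple root \cite{Hb}. Every simple root is a wall.

A $(-1)$-curve $G$ with $G\cdot\alpha\ge0$ stays irreducible on $Y_0$, because $(G-\lambda\alpha)^2<-1$ for $\lambda>0$. In particular, at least two $(-1)$-curves of $Y_0$ meet $R$ exactly once.

A \emph{limit} of a family $Z$ on $Y$ is a point of the special fibre of its closure over $T$. If $Z$ is free, the cycles of its limits form a set of pure dimension $k-1$. A limit over a general point of a component of this set is a \emph{general limit}. It consists of a general member $C_0$ of a family on $Y_0$, with trees of degree zero attached.

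\subsection{Evaluation Maps}

In this subsection $Y_*$ is either $Y$ or the special fibre at a real wall. In the first case $R$ is empty.

\begin{lem}\label{ev}
Let $P$ be an irreducible generically finite cover of a family of degree $k\ge3$ on $Y_*$, with universal curve $\cC$. Then the general fibre of $\cC\to Y_*$ is irreducible.
\end{lem}
\pf Let $\bar Y$ be the contraction of $R$. Normalize $\bar Y$ in the algebraic closure of its function field inside that of $\cC$, and let $h:\tilde Y\to\bar Y$ be the minimal resolution. Write $K_{\tilde Y}=-h^*E+\Theta$, with $\Theta\ge0$ the ramification divisor. The curves lift to curves $C'$ moving in $k-1$ dimensions, so $\Theta\cdot C'=0$ and $C'^2>0$. Thus $\tilde Y$ is rational and the support of $\Theta$ is negative definite.

Let $E'$ be the reduced preimage of $E$. The divisor $K_{\tilde Y}+E'$ is equivalent to $\Theta-(h^*E-E')$, so it has at most one section. Since $\tilde Y$ is rational, the genera of the components of $E'$ add up to at most one. So exactly one component dominates $E$. It meets $C'$, and hence it is not in $\Theta$.

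If $\Theta\ne0$, choose a component $\Gamma$ with $\Theta\cdot\Gamma<0$. We have $h^*E\cdot\Gamma\ge0$, so by adjunction $\Gamma$ is a $(-1)$-curve and $h^*E\cdot\Gamma=0$. Then $h$ contracts $\Gamma$, against minimality. Hence $\Theta=0$, and the normalization is \'etale over $Y_*\setminus R$. This surface is simply connected, since a $(-1)$-curve meets $R$ once if $R\ne\emptyset$. So $h$ is birational.\bo

\begin{lem}\label{sep}
Let $C$ be a general member of a family of degree $k\ge4$ on $Y_*$. Let $x\ne x'$ be points of $C$ lying on an irreducible curve $\Gamma\ne E$. Then $C$ specializes to a map with cycle $C_a+C_b+iR$, where $(C_a,C_b)$ is a general pair of members of two free families. If $i=0$, then $x$ tends to a point of $C_a$ and $x'$ to a point of $C_b$.
\end{lem}
\pf Pass to a cover on which $x$, $x'$ and a point $e\in C\cap E$ are marked. Require $e$ to map to a generic point $q\in E$. We obtain a cover of a family of degree $k-1$ on the blow-up at $q$, to which Lemma \ref{ev} applies. Let $t$ be the coordinate on $C$ with values $0,\infty,1$ at $x,x',e$. If $t$ were constant on the fibres of the evaluation map, it would be a rational function on $Y_*$ with both a zero and a pole along $\Gamma$.

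Hence $t(c)$ is not constant when a further marked point $c$ is required to map to a general point $p$. It stays non-constant on a curve cut out by $k-4$ more general points, because the tangent direction of this curve is general. At a zero of $t(c)$, a node separates $\{c,x\}$ from $\{e,x'\}$. Since $p,q\notin\Gamma\cup R$, each side has positive degree. The map passes through $k-2$ general points, so its part of positive degree is a general pair. The two curves contain $p$ and $q$ respectively, so both are free.\bo

\section{Splitting a Family}

\subsection{Gluing}

Let $Z_1,Z_2$ be free families on $Y$, one of which has degree at least three. By Lemma \ref{ev}, the unions $C_1\cup C_2$ of general members, joined at any intersection point, form an irreducible set. They are unobstructed, so they lie in a unique family, denoted by $Z_1+Z_2$.

We shall use the following \emph{chain principle}. Suppose that a family $Z$ contains a chain $C_1\cup C_2\cup C_3$ of distinct curves, forming a general triple in three families. The node $C_1\cap C_2$ persists on a divisor of $Z$, while chains of three curves have codimension two. So $Z$ contains a general pair, formed by a deformation of $C_1$ and a member of a family containing $C_2\cup C_3$.

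Rigid curves are not known to be immersed, so gluing them needs an argument.

\begin{lem}\label{glue}
Let $\gamma$ be a rigid curve on $Y$, and let $Z_2$ be a family of degree at least four with $\gamma\cdot Z_2>0$. Exactly one family contains a union of $\gamma$ and a general $C\in Z_2$. It contains all such unions.
\end{lem}
\pf Each union lies in some family, by (D2). If $\gamma\cdot C=1$, then $\gamma$ is a $(-1)$-curve by the Hodge Index Theorem, and the union is unobstructed. Otherwise let $x\ne x'$ be points of $\gamma\cap C$, and let $Z$ contain $\gamma\cup_xC$. By Lemma \ref{sep}, $Z$ contains a chain $\gamma\cup_xC_a\cup C_b$ with $x'\in C_b$. By the chain principle $Z=Z_a+Z_b$, where $\gamma\cup_xC_a\in Z_a$ and $C_b\in Z_b$. Hence $Z$ contains $C_a\cup_x\gamma\cup_{x'}C_b$. By symmetry, so does every family containing $\gamma\cup_{x'}C$.

At this last chain the space of stable maps is a local complete intersection. It is smooth in codimension one, by (D3) and because the general point of each boundary divisor through the chain is a union of two free curves. So it is normal there, and only one family contains the chain.\bo

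We denote this family by $\gamma+Z_2$, and call $\gamma$ a \emph{piece} of it. Two consequences will be used often.
\begin{enumerate}
\item[(G1)] Distinct families of degree at least five on $Y$ do not share a divisor of maps that are birational onto their image.
\item[(G2)] Let $Z=Z_1+Z_2$, and let $f_i$ be a limit of $Z_i$. Joining $f_1$ and $f_2$ at an isolated point of their fibre product over $Y_0$ gives a limit of $Z$. Indeed, such a point deforms with the two maps.
\end{enumerate}

\begin{lem}\label{piece}
If $n\ge 9$, every family $Z$ of degree at least six on $Y$ has a piece other than $E_n$.
\end{lem}
\pf By Lemma \ref{sep} we can write $Z=Z_1+Z_2$ with both summands free. Take $k_1=k(Z_1)$ minimal. Then $k_1\le3$, since otherwise we could break $Z_1$ and apply the chain principle. In particular $Z_2^2>0$.

The members of $Z_1$ through $k_1-2$ general points give a ruled surface dominating $Y$. A class on $Y$ that is orthogonal to all components of fibres pulls back to a multiple of the fibre. So the classes of these components span a space of dimension at least $n$. Choose a reducible fibre $\gamma\cup C$ whose components are not in the span of $Z_1$ and $E_n$. We can name them so that $\gamma$ is rigid and $C\cdot Z_2>0$. Attach a general member of $Z_2$ to $C$ and apply the chain principle.\bo

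\subsection{Splitting Near a Limit}

Let $\pi$ be a family of genus zero nodal curves with smooth general fibre, and let $L,L'$ be line bundles of degree zero on the fibres. We use the standard relation (cf.\ \cite{Pa})
\begin{equation}\label{pairing}
\pi_*(L\cdot L')=-\sum_q\deg(L|_{C_q})\deg(L'|_{C_q})\,\delta_q .
\end{equation}
Here, locally on the base, $q$ runs over the nodes of a fibre, $C_q$ is one side of $q$, and $\delta_q$ is the divisor of the parameter that smooths $q$.

Limits may contain multiple covers, for which the chain principle fails. The next lemma replaces it.

\begin{lem}\label{split}
Let $Z$ have degree at least five. Let $f$ be a limit of $Z$ whose part of positive degree is $C_1+C_2$, where the integral curves $C_i$ meet $E$ transversally at distinct points. In the normalized closure of $Z$, let $\Phi$ be the connected component through $f$ of the fibre of the cycle map. Then $Z=Z_1+Z_2$, and $\Phi$ contains a map $f_1\cup f_2$, where $f_i$ is a limit of $Z_i$ containing $C_i$.

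For each node $q$ of $f$ separating $C_1$ from $C_2$, let $\mu_q$ be the class of the side containing $C_1$. Suppose that $A$ is a class and $a$ is an integer such that $A\cdot\mu_q\le a$ for all $q$, with at least one strict inequality. Then we can arrange that $A\cdot Z_1<a$.
\end{lem}
\pf The first assertion is the case $A=0$, $a=1$. Pass to a normal finite cover carrying a universal map $u$ and sections $c,e$ which mark points of $C_1\cap E$ and $C_2\cap E$. By (\ref{pairing}),
$$D:=\sum_{q\text{ separating }c,e}(A\cdot\mu_q-a)\,\delta_q=\pi_*\Bigl((e-c)\cdot\bigl(u^*A-ac-(A\cdot Z-a)e\bigr)\Bigr).$$
Consider a complete curve near $\Phi$ with constant cycle. Over it the image of $u$ is a curve. The sections $c,e$ are disjoint and are contracted by $u$, and their normal bundles are trivial. So $D$ has degree zero on this curve.

By hypothesis $D$ has negative order along a general arc through $f$, so it is not effective near $\Phi$. By the Negativity Lemma (\cite{KM}, Lemma 3.39), $D$ has a negative coefficient on some divisor which meets $\Phi$ and is not contracted by the cycle map. The members of this divisor have two parts of positive degree. By the dimension count of Section 1.1 it is not contained in the special fibre, and its general member is a general pair in two families $Z_1,Z_2$. The sign of the coefficient gives $A\cdot Z_1<a$.\bo

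\begin{lem}\label{transfer}
Let $Z=\gamma+Z_2$ have degree at least five. In a degeneration with wall $\rho$, suppose that the limit of $\gamma$ is a rigid curve $\gamma_0$ plus curves of total class $\lambda\rho$, with $\lambda>0$. Suppose that a general limit of $Z_2$ is $C_0$ plus curves of total class $j\rho$, with $j<C_0\cdot\rho$. Then $Z=\gamma'+Z_2'$, where $\gamma'$ has class $\gamma-i\rho$ for some $1\le i\le\lambda$. Moreover $\gamma'$ and $Z_2'$ have limits of the same form, with the same $\gamma_0$ and $C_0$.
\end{lem}
\pf Let $\Gamma$ be a curve of degree zero in the limit of $\gamma$. The curve $C_0$ meets $\Gamma$ in more than $j$ points, and it carries at most $j$ trees. So one of these points carries no tree. By (G2) we can join the two limits there. Apply Lemma \ref{split} with $C_1=\gamma_0$, with $A$ ample on $Y_0$, and with $a=A\cdot\gamma$.\bo

\section{Real Walls}

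In this section $Y_0$ contains a $(-2)$-curve $R$ of class $\alpha$.

\subsection{A Local Model}

Call a stable map $f$ to $Y_0$ \emph{admissible} if it is birational onto an image not containing $R$, and either it is irreducible, or it has two components one of which is general in a free family. A \emph{decoration} of $f$ is obtained by attaching, at points $x$, trees that cover $R$ with degrees $i_x$. Its \emph{divisor} is $S=\sum i_xx$.

\begin{lem}\label{model}
Let $f$ be admissible of degree $k$.

{\rm (a)} If a decoration of $f$ is a limit of a family, then its divisor satisfies $S\le f^*R$.

{\rm (b)} Let $k\ge5$ and $0\le S\le f^*R$. There is a family $Z(f,S)$ on $Y$, unchanged under small deformations of $(f,S)$, which is the only family that can have a decoration with divisor $S$ as a limit.
\end{lem}
\pf Choose a $(-1)$-curve $G$ on $Y_0$ with $G\cdot R=1$ which is not in the image of $f$. Over $T$, contract $G$ and then the image of $R$. We get a family of surfaces with sections $p,p'$ of $E$ that agree at the closed point. The total exceptional divisors over $p$ and $p'$ restrict to $R+G$ and $G$ on $Y_0$. Let $m,m'$ be their products with the class $\beta=[f]+(\deg S)\alpha$.

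Let $\cQ$ parametrize triples $(u,D,D')$ of the following kind. The map $u$ is a stable map to the contracted family. The divisors $D,D'$ are effective of degrees $m,m'$ and lie in the smooth locus of the domain. We require $D+D'\le u^*E$, and $u(D)=p$ and $u(D')=p'$ as schemes. Choosing $D,D'$ adds $m+m'$ parameters, and the conditions are $2(m+m')$ equations. So $\cQ$ has expected dimension $k-1$ over $T$.

A decoration that is a limit gives a point of $\cQ$ with
\begin{equation}\label{DD}
D=f^*(R+G)-S,\qquad D'=f^*G+S .
\end{equation}
Since $D'\le u^{-1}(p)=f^*(R+G)$, this proves (a).

Conversely, (\ref{DD}) defines a point of $\cQ$ for every $S\le f^*R$, continuously in $(f,S)$. Nearby points of $\cQ$ give effective cycles of class $\beta$ which contain neither $G$ nor its deformations nor those of $R+G$. So, near our point, the generic fibre of $\cQ$ is a space of birational stable maps to $Y$. The special fibre is quasi-finite over spaces of birational stable maps of degree $k$ to $Y_0$ whose images do not contain $R$. Hence both fibres have dimension $k-1$, and $\cQ$ is a local complete intersection, flat over $T$.

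At a general point of the special fibre, the corresponding map $f'$ is a free immersion transverse to $R+G$, and $D,D'$ are given by (\ref{DD}) for a subset of $f'^*R$. The tangent space of the fibre is then $H^0(N_{f'})$, so $\cQ$ is smooth there. By Hartshorne's Connectedness Theorem, the components of $\cQ$ through our point are linked through divisors. These divisors must meet the generic fibre. By (G1), all the components belong to one family.\bo

If $f$ is general in a free family, (a) says that each attached tree is a single copy of $R$. We call it a \emph{leaf}. By (D4), the map $f$ with leaves at any subset $S$ of $f^*R$ is a limit of exactly one family. This defines $Z(f,S)$ for such $f$ in all degrees $k\ge2$.

The \emph{depth} of a family is the largest number of leaves in its general limits. An admissible map deforms on $Y_0$ to a general member of a family, and $S$ deforms with it. So (b) gives:
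\begin{enumerate}
\item[(L1)] If $k\ge5$ and a decoration with divisor $S$ is a limit of $Z$, then $Z$ has depth at least $\deg S$.
\end{enumerate}
We also need the following.
\begin{enumerate}
\item[(L2)] Suppose that a limit of a free family $Z$ has a component $C$ of multiplicity one which meets $R$ transversally at $x$, and that the tree attached at $x$ is a single copy of $R$. Then $Z$ has positive depth.
\end{enumerate}
Indeed, on a connected set of maps with constant cycle, the class of the tree attached at each point of $C$ is constant. So this leaf is present on the whole connected fibre of the cycle map. But a map with such a leaf is not a specialization of curves on $Y_0$ that do not contain $R$, since their local intersection number with $R$ would be $1-2<0$.

\subsection{Uniqueness}

\begin{prop}\label{unique}
Let $k(\beta)\ge6$ and $\beta\cdot\alpha\ge0$. Suppose that $M(Y,\beta-j\alpha)$ is irreducible or empty for all $j\ge1$. Then at most one family of class $\beta$ has positive depth.
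\end{prop}
\pf Let $Z$ have depth $j\ge1$, and put $\beta'=\beta-j\alpha$. Thus $\beta'\cdot\alpha\ge2j$. Call a family $P$ of class $\beta'$ on $Y_0$ \emph{good} if $Z(f,S)=Z$ for general $f\in P$ and some $S$.

{\bf Step 1.} If a limit of $Z$ has cycle $C_1+C_2+JR$, where $(C_1,C_2)$ is a general pair in two families and $C_1\cdot C_2>0$, then $J\le j$.

Take $f_1$ and $f_2$ from Lemma \ref{split}, join them at a point of $C_1\cap C_2$ by (G2), and apply (L1).

{\bf Step 2.} If $P$ is good, then $Z(f,S)=Z$ for every subset $S$ with $j$ elements.

It suffices to exchange a point $x\in S$ with a point $x'\notin S$. Apply Lemma \ref{sep} with $\Gamma=R$, carrying the leaves along. By Step 1 we have $i=0$. Hence
$$Z(f,S)=Z(C_a,S_a)+Z(C_b,S_b),$$
$$Z(f,S-x+x')=Z(C_a,S_a-x)+Z(C_b,S_b+x').$$
By (G2), both families have as a limit the chain $C_a\cup_xR\cup_{x'}C_b$ with the remaining leaves. It is unobstructed by (D4), so the families coincide.

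{\bf Step 3.} Let $V$ be the normalization of the image, under the cycle map, of the closure of $M(Y,\beta')$ over $T$. The components of its special fibre correspond to the general limits. We claim that a component which meets a good $P$ in codimension one is itself a good family.

Let $y$ be a general point of the intersection, and let $f\in P$ lie over $y$. Let $i$ be the multiplicity of $R$ in its cycle. Carrying $j$ leaves along, we obtain a limit of $Z$ whose cycle contains $R$ with multiplicity $i+j$.

Suppose first that the part of positive degree is integral, or that it is a general pair with $C_1\cdot C_2>0$. Then $i=0$, by (L1) or by Step 1. Only finitely many maps have this cycle, and the fibre over $y$ is connected, so $f$ is the only map over $y$. Hence the other component is a family containing $f$. It is good by Lemma \ref{model}(b).

It remains to treat a general pair with $C_1\cdot C_2=0$. We may assume $k(C_2)\ge3$. Then $C_1$ is a $(-1)$-curve, and $k(C_2)\ge5$. The map $f$ is a specialization of curves not containing $R$. So a maximal connected subcurve of degree $i'$ over $R$ is attached at points whose total contact with $R$ is at least $2i'$. In particular $C_2$ carries only one tree, which contains $C_1$. Let $x_0$ be its point of attachment, and put $r=C_1\cdot R$.

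If $r=1$, then $f$ is the transverse chain $C_1\cup R\cup C_2$. It is unobstructed and it is the only map over $y$, so no second component contains $y$.

If $r\ge2$, then $(R+rC_1)^2\ge2$ and $C_2^2\ge3$. The Hodge Index Theorem gives $C_2\cdot R\ge3$. Fix two points $x,x'\ne x_0$ of $C_2\cap R$. By Step 2 we may carry the leaves so that one arrives at $x$ and none arrives at $x'$. As in (L2), this property holds on the whole connected fibre $\Phi$. So Lemma \ref{split} gives $Z=\gamma+Z(C_2,S_2)$, with $x\in S_2$ and $x'\notin S_2$.

Apply Lemma \ref{sep} to $C_2,x,x'$. No copy of $R$ appears, since otherwise $(C_a+C_b)\cdot C_1<0$. As in Step 2, the family $Z(C_2,S_2)$ has as a limit the chain $C_a\cup R\cup C_b$ with the other leaves. Smoothing this chain on $Y_0$ gives a general limit with one leaf fewer. Its main component $C_2^+$ has class $C_2+\alpha$, so it meets $C_1$. Let $P^+$ be a family on $Y_0$ containing $C_1\cup C_2^+$. It can be chosen in terms of $C_1,C_2,x,x'$ alone. By (G2) and Lemma \ref{model},
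$$Z=Z(f^+,S^+),\qquad f^+\in P^+\text{ general},\qquad \deg S^+=i+j-1 .$$
Thus $i=1$ and $P^+$ is good.

Now $f$ is a chain without leaves, and it is the only map over $y$. So the other component is a family $P'$ containing $f$. Carry $j$ leaves along $P'$, with one arriving at $x$ and none at $x'$. The same construction shows that the resulting family on $Y$ has the form $Z(f^+,S')$. By Step 2 for $P^+$, it equals $Z$. So $P'$ is good.

{\bf Step 4.} The generic fibre of $V$ is geometrically irreducible. By Bertini's Theorem and Zariski's Connectedness Theorem, its special fibre is connected in codimension one. By Step 3, all general limits of $M(Y,\beta')$ are therefore without leaves and belong to good families.

Let $Z'$ be another family of positive depth $j'$. By symmetry we may assume $j'\ge j$. Removing $j$ leaves from a general limit of $Z'$ with $j'$ leaves gives a general limit of $M(Y,\beta')$. Hence $j'=j$, and $Z'=Z$ by Step 2.\bo

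\subsection{Existence}

\begin{lem}\label{exist}
Let $\beta\in\cN$ have degree at least two, and suppose that it is not $r$ times a conic with $r\ge2$. Then $M(Y,\beta)\ne\emptyset$.
\end{lem}
\pf We use induction on $\beta^2$. We may assume that $\beta$ is reduced and that $m_n\ge1$. For $n\le8$ the statement is \cite{Te}, Proposition 4.6. Let $n\ge9$, and write $\beta=K_n+\beta_1$.

The class $\beta_1$ is reduced of degree at least two. So its expression in the generators involves one of $H$, $F$, $Q$, $K_i$ with $i\le7$, or $2K_8$. Subtracting $E_{n-1}$ from any of these gives a $(-1)$-curve or a class in $\cN$. Since $K_n$ has product one with every $(-1)$-curve, we get $\beta-E_{n-1}\in\cN$. Hence $\beta-\alpha\in\cN$ for $\alpha=\alpha_{n-1}$, and this class has smaller square.

Pass to the wall $\alpha$. If $\beta-\alpha$ is $r$ times a conic, attach $r$ general members of the conic class to $R$. Otherwise, by induction, there is a general limit of class $\beta-\alpha$, say with $i$ leaves. Its main component meets $R$ in $\beta\cdot\alpha+2i+2$ points, so we can attach one more leaf. In both cases we conclude by (D4) and (D2).\bo

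\section{The Walls of a Rigid Curve}

A \emph{wall of} a rigid curve $\gamma$ is the wall of a degeneration in which $\gamma$ becomes reducible. We write a wall as $\rho=eH-\sum r_iE_i$, and $|\cdot|$ denotes the Euclidean norm.

\subsection{Walls Close to the Curve}

\begin{lem}\label{near}
Let $\gamma$ be a rigid curve on $Y$ whose class $dH-\sum m_iE_i$ is reduced. Then $\gamma$ has $n-2$ linearly independent walls which are not proportional to $\gamma-E_n$ and satisfy
\begin{equation}\label{close}
0<e\le d,\qquad \Bigl|\frac re-\frac md\Bigr|\le\frac3{\sqrt d}.
\end{equation}
\end{lem}
\pf Let $A=\sum a_iE_i\ne0$ satisfy $A\cdot\gamma=0$. For $v\in\mathbb Z^n$ put $\rho(v)=\sum r_iv_i$ and $\gamma(v)=\sum m_iv_i$. Spread $\gamma$ out over a proper generically finite cover of $B$, and restrict to a general translate of the curve $t\mapsto(v_1t,\dots,v_nt)$. We compute $A^2$ on the resulting ruled surface, dividing all intersection numbers by the degree of the cover.

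The sections $p_i$ and $p_l$ meet in $(v_i-v_l)^2$ points. So the total exceptional divisors satisfy $\cE_i\cdot\cE_l=m_l(v_i-v_l)^2$ for $i<l$. Just before the $i$-th blow-up, the normal bundle of $E$ has degree $\nu_i=9v_i^2-\sum_{l<i}(v_i-v_l)^2$ along $p_i$. Just after it, the exceptional divisor restricts to itself as $\nu_i$ fibres minus its intersection with $E$. At that stage the curve cuts on $E$ the divisor $\sum_{l>i}m_lp_l$, plus the point $-\sum m_lp_l$. Therefore
$$\cE_i^2=m_i\nu_i-\bigl(v_i+\gamma(v)\bigr)^2-\sum_{l>i}m_l(v_i-v_l)^2 .$$
A divisor of $B$ with wall $\rho$ meets our curve transversally, in general points. Their number is a constant multiple of $\rho(v)^2$. So (\ref{pairing}) gives
\begin{equation}\label{moment}
\begin{split}
\sum_\rho n_\rho(A\cdot\rho)^2\rho(v)^2={}&\sum_ia_i^2\Bigl(\bigl(v_i+\gamma(v)\bigr)^2-9m_iv_i^2\Bigr)\\
&+\sum_{i<l}m_l(a_i-a_l)^2(v_i-v_l)^2 .
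\end{split}
\end{equation}
The sum on the left runs over the finitely many walls of $\gamma$, and the weights $n_\rho\ge0$ do not depend on $A$ or $v$. The identity extends to rational $v$.

We have $\sum m_i=3d-1$ and $\sum r_i=3e$. Since $\gamma^2>0$, we also have $d\ge3$ and $m_i<d$. Taking $v=(1,\dots,1)$ gives
$$\sum n_\rho(A\cdot\rho)^2e^2=\sum a_i^2(d^2-m_i)\ge\tfrac23d^2|a|^2 .$$
Next take $v_i=d\delta_{is}-m_s/3$. Then $\rho(v)=dr_s-em_s$ and $v_i+\gamma(v)=d\delta_{is}$. Summing over $s$ gives
$$\sum n_\rho(A\cdot\rho)^2|dr-em|^2\le d^2|a|^2+2d^2\sum_{i<l}m_l(a_i-a_l)^2\le6d^3|a|^2 .$$
For the last step, note that $m_l=\min(m_i,m_l)$ for $i<l$. The matrix of these minima is positive semidefinite, with row sums at most $3d-1$.

Comparing the two inequalities, some wall with $A\cdot\rho\ne0$ satisfies $|dr-em|^2\le9de^2$. This gives (\ref{close}). Finally, let $A$ range over the classes with $a_n=0$. They form a space of dimension at least $n-2$, and they are orthogonal to $\gamma-E_n$.\bo

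\subsection{Crowded Walls}

Let $C$ be a reduced class of positive degree and positive square. An imaginary wall $\rho$ is \emph{crowded for} $C$ if $C=C_0+j\rho$ with $C_0^2\ge0$ and $1\le C_0\cdot\rho\le j$. These are the imaginary walls at which Lemma \ref{transfer} may not apply.

\begin{lem}\label{crowd}
Suppose that eight linearly independent walls are crowded for $C$ and have plane degree at most $d$. Then two of them have plane degrees $e,e'$ with $6ee'<\sqrt d$.
\end{lem}
\pf Let $\rho$ be crowded, and put $x=\rho^2+2$ and $s=C_0\cdot\rho$. Split $\rho=\rho^\parallel+\rho^\perp$ along $C$ and $C^\perp$. On each summand write $\|w\|^2=|w^2|$. Then
$$\|\rho^\perp\|^2=\frac{s^2-C_0^2\rho^2}{C^2}\le\frac{s^2}{2js+j^2\rho^2}\le\frac1x,\qquad \|\rho^\perp\|^2\le\|\rho^\parallel\|^2\le x .$$

First we show that $\rho$ is reduced. Certainly $\rho\cdot E_n\ge0$. For a simple root $\alpha$ put $z=C\cdot\alpha/\|C\|\ge0$. Then
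$$\rho\cdot\alpha\ge\|\rho^\perp\|\bigl(z-\sqrt{z^2+2}\bigr)\ge-1 .$$
Equality throughout would force $z=0$ and $\rho^\perp\in\mathbb R\alpha$. Then $\rho^\parallel$ would have degree zero, whereas $k(C)>0$. So $\rho\cdot\alpha\ge0$.

Next we show that $e\le4x$, and that $x\ge4$ unless $\rho=K_9$. Let $N$ be the last index with $r_N>0$. Then $N\ge9$, and if $N=9$ then $\rho=K_9$, $e=3$ and $x=2$. If $N\ge10$, write $\rho=cK_N+\sum c_DD$, where $D$ runs over $H,F,Q$ and the $K_i$ with $i<N$. Since $\rho$ has degree zero, $c\le\sum c_Dk(D)$. Each $D$ satisfies $D\cdot H+3k(D)\le4\rho\cdot D$, because
$$\rho\cdot H\ge3,\quad\rho\cdot F\ge2,\quad\rho\cdot Q\ge4,\quad\rho\cdot K_i\ge N-i .$$
Summing, and using $\rho\cdot K_N=0$, we get $e\le4\rho^2$. In particular the even number $\rho^2$ is positive.

Order the eight walls so that $x_1\le\dots\le x_8$, and put $\Pi_t=x_1\cdots x_t$. Thus $x_1\ge2$ and $x_2\ge4$. For $t\ge2$ the Gram determinant of $\rho_1,\dots,\rho_t$ is a non-zero integer. Expanding $\rho_1\wedge\dots\wedge\rho_t$ along $C$ gives
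$$1\le\sum_{i\le t}\|\rho_i^\parallel\|\prod_{l\ne i}\|\rho_l^\perp\|,\qquad\text{hence}\qquad\Pi_t\le(x_1+\dots+x_t)^2 .$$
Dividing by $x_t$, we find $\Pi_{t-1}\le x_t+(t^2-1)x_{t-1}$. For $t\ge5$ we have $t^2-1\le\frac34\cdot2\cdot4^{t-3}\le\frac34\Pi_{t-2}$, and so $x_t\ge\Pi_{t-1}/4$. Iterating,
$$d^2\ge x_8\ge(\Pi_4/4)^8\ge(4\Pi_2)^8 .$$
Since $\Pi_2\ge8$, this gives $\sqrt d\ge16\Pi_2^2>96\Pi_2\ge6e_1e_2$.\bo

\section{Curves of Genus Zero}

\begin{thm}\label{cubic}
If $k(\beta)\ge6$, then $M(Y,\beta)$ is irreducible or empty.
\end{thm}
\pf We may assume $\beta\in\cN$, and we use induction on $\beta^2$, for all $n$ at once. After changing the blow-down and forgetting points of multiplicity zero, $\beta$ is reduced and $m_n\ge1$. If $n\le8$, then $Y$ is a general del Pezzo surface, and the statement is \cite{Te}, Theorems 6.1 and 6.2. Let $n\ge9$. Every real wall $\alpha$ has $\beta\cdot\alpha\ge0$, so by induction Proposition \ref{unique} applies to it. Fix a family $Z$ of class $\beta$, and a class $A$ that is ample on all the fibres of $\cY$.

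{\bf Step 1.} If $Z$ has depth zero at all real walls, then it has a piece which is a $(-1)$-curve other than $E_n$.

By Lemma \ref{piece} we can write $Z=\gamma+Z_2$ with $\gamma\ne E_n$. Take $A\cdot\gamma$ minimal, and suppose that $\gamma$ is not a $(-1)$-curve. Then $\gamma^2>0$.

In any splitting of $Z$ into two free families, both classes are reduced. Otherwise one of them would have leaves at a simple root, and $Z$ would have positive depth by (G2) and (L2). Break a member of $Z_2$ into free curves $C_a\cup C_b$. The curve $\gamma$ meets both, so by the chain principle each of them occurs in such a splitting of $Z$. Hence the class of $Z_2$ is reduced.

Let $\rho$ be a wall of $\gamma$ which is not proportional to $\gamma-E_n$, and use the notation of Lemma \ref{transfer}. The minimality of $\gamma$ gives $j\ge C_0\cdot\rho$. If $\rho$ were real, then $C_0\cdot\rho=Z_2\cdot\rho+2j$ would force $j=C_0\cdot\rho=0$. Then $\gamma_0\cdot C_0=\gamma\cdot Z_2>0$, and $Z$ would have positive depth by (G2) and (L1). So $\rho$ is imaginary, and it is crowded for $Z_2$.

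It follows that $\gamma$ is reduced. Indeed, a simple root $\alpha$ with $\gamma\cdot\alpha<0$ would be a real wall of $\gamma$, and $\gamma\ne E_n+i\alpha$ because $(E_n+i\alpha)^2<0$.

By Lemma \ref{near} there are $n-2$ independent crowded walls satisfying (\ref{close}). For $n=9$ this is absurd, since $K_9$ is the only imaginary wall. For $n\ge10$, any two of them satisfy
$$\frac1{ee'}\le\Bigl|\frac re-\frac{r'}{e'}\Bigr|\le\frac6{\sqrt d},$$
which contradicts Lemma \ref{crowd}.

{\bf Step 2.} The same conclusion holds if $Z$ has positive depth at a real wall $\alpha$.

Let $j\ge1$ be maximal such that $\beta'=\beta-j\alpha$ has $M(Y,\beta')\ne\emptyset$. Put $s=\beta'\cdot\alpha\ge2j$. We claim that there are two $(-1)$-curves $G$ with
\begin{equation}\label{G}
M(Y,\beta'-G)\ne\emptyset,\qquad G\cdot\alpha\le s/2 .
\end{equation}
To prove the claim we use a basis in which $\beta'$ is reduced.

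Suppose $\beta'\cdot E_4=0$. Then $E_4,E_5,E_6$ satisfy the first condition, by Lemma \ref{exist}. Let $r_4,r_5,r_6$ be their products with $\alpha$. Since $\beta'^2\ge4$, the Hodge Index Theorem for $\alpha+\sum r_iE_i$ gives $\sum r_i^2\le s^2/4+2$. So at most one $r_i$ exceeds $s/2$.

Suppose $\beta'\cdot E_4>0$. For each generator $D$ of positive degree, the class $\frac6{k(D)}D-F$ is non-negative on all $(-1)$-curves other than $E_1$; this is checked on a del Pezzo surface. Since $k(\beta')\ge6$ and $\beta'\cdot E_1>0$, we get $\beta'-F\in\cN$.

Moreover $F\cdot\alpha\le s$. Otherwise $\beta'-F-\alpha$ would lie between $\beta'-F$ and its reflection in $\alpha$, and so it would belong to $\cN$. By Lemma \ref{exist} and the maximality of $j$, the class $\beta'-\alpha$ would then be a multiple of a conic. It would equal $rF$ with $r\ge3$, giving the absurd $s+2=rF\cdot\alpha>3s$.

For $i=2,3$ write $F=G+G'$, with $\{G,G'\}=\{E_i,F-E_i\}$ and $G\cdot\alpha\le s/2$. Since $\beta'\cdot G'>0$, the class $\beta'-G=(\beta'-F)+G'$ lies in $\cN$ and has positive square. Lemma \ref{exist} completes the proof of the claim.

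Return to the original basis, and choose $G\ne E_n$ satisfying (\ref{G}). Let $C_0$ be the main component of a general limit of class $\beta'-G$, with $i$ leaves. It meets $R$ in $s-G\cdot\alpha+2i\ge j+2i$ points. Choose a set $S$ of $j+i$ of them, and form the family $Z'=G+Z(C_0,S)$ of class $\beta$.

We join the two limits so that a leaf survives. If $G\cdot\alpha<0$, the limit of $G$ contains $R$, and we join it to $C_0$ at a point of $C_0\cap R$ outside $S$. If $G\cdot\alpha\ge0$ and $i\ge1$, we join $G$ to $C_0$ or to one of the leaves, of which there are at least two. If $G\cdot\alpha\ge0$ and $i=0$, then $G\cdot C_0>0$ and we join $G$ to $C_0$. By (L2), $Z'$ has positive depth. So $Z'=Z$ by Proposition \ref{unique}.

{\bf Step 3.} The curve $E_{n-1}$ is a piece of $Z$.

Write $Z=G+Z_2$, where $G\ne E_n$ is a $(-1)$-curve with $A\cdot G$ minimal. Some simple root has $G\cdot\alpha=-r<0$. At this wall, let the limit of $G$ be $\gamma_0+\lambda R$. Lemma \ref{model}(a) gives $\lambda\ge r$, and $\gamma_0^2\ge-1$ gives $\lambda\le r$. So the class of $\gamma_0$ is the reflection of $G$.

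The main component of a general limit of $Z_2$ with $j$ leaves meets $R$ in at least $r+2j$ points. So Lemma \ref{transfer} can be applied repeatedly until $\lambda=0$, and the reflection of $G$ is a piece of $Z$. By minimality it is $E_n$. Hence $G=E_{n-1}$.

{\bf Step 4.} Fix one degeneration with wall $\alpha_{n-1}$, and write $Z=E_{n-1}+Z_2$. The limit of $E_{n-1}$ is $E_n\cup R$. Take a general limit of $Z_2$, with main component $C_0$ and $j$ leaves. If $j=0$, then $E_n\cdot C_0=m_n>0$, and we join $E_n$ to $C_0$. If $j>0$, then $C_0\cdot R>j$, and we join $R$ to $C_0$ at a point without a leaf. By (L2), $Z$ has positive depth. This holds for every family of class $\beta$, so Proposition \ref{unique} finishes the proof.\bo

Let $U$ be the smooth projective variety parametrizing sequences of $n$ blow-ups of the plane. It contains $B$. From now on $X$ is the geometric generic fibre over $U$; as a scheme it is isomorphic to a very general fibre. By specialization to $Y$, every rational curve on $X$ has positive degree, and the dimension counts of Section 1.1 hold on $X$.

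\begin{cor}\label{zero}
If $k(\beta)\ge6$, then $M(X,\beta)$ is irreducible or empty.
\end{cor}
\pf Specialize $X$ to $Y$. The cycles of the limits of any family move in $k-1$ dimensions, so they include a general member of $M(Y,\beta)$. This member is unobstructed, so it is a limit of only one family.\bo

\section{Curves of Higher Genus}

In this section $g\ge1$ and $k=k(\beta)\ge12g+6$. Adding points of multiplicity zero, we assume $n\ge9$. Let $V$ be a component of $V_{g,\beta}$. A general member of $V$ is a nodal curve \cite{CH}, and we denote its normalization by $f:C\to X$. Call $V$ \emph{balanced} if $f^*\cT_X$ has no quotient line bundle of degree at most $6g$.

\subsection{Balanced Components}

Let $C_0$ be an irreducible rational curve with $g$ nodes. The domain of a stable map with stabilization $C_0$ has one component dominating $C_0$, which we call the \emph{core}. The rest consists of rational trees over points of $C_0$, which we call \emph{tails}. We say that the core is \emph{simple} if its image is a curve of multiplicity one in the cycle.

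\begin{lem}\label{core}
If $V$ is balanced, then its members specialize to a stable map with stabilization $C_0$ and simple core.
\end{lem}
\pf Put $N=4g+2$. For every effective divisor $D$ of degree at most $N$ we have $H^1(f^*\cT_X(-D))=0$. So $C$ has general moduli, and $f$ lies in a component of ${\rm Hom}(C,X)$ of dimension $m=k+2-2g$. A member of this component sends $N$ general points $c_i$ to $N$ general points $x_i$, and passes through $h=m-2N$ further general points.

Degenerate $C$ to $C_0$. The limits of the graphs form a set of cycles on $C_0\times X$ of pure dimension $m$, and all their components are rational. Suppose that no limit has a simple core. Let $y$ be a limit satisfying the above conditions for general $c_i\in C_0$. Thus, for each $i$, either the core sends $c_i$ to $x_i$, or the tail over $c_i$ passes through $x_i$.

Assign each $x_i$ to a corresponding component of the image of $y$. A constant core accounts for at most one $x_i$, which we leave unassigned. Assign each further point to a component containing it. Consider a component $\Gamma$ of multiplicity $\mu$, to which $j$ of the $x_i$ and $h_\Gamma$ further points are assigned. Then $k(\Gamma)\ge j+h_\Gamma+1$.
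\begin{itemize}
\item If $\mu=1$, then $\Gamma$ lies in one tail, so $j\le1$ and $k(\Gamma)\ge2j+h_\Gamma$.
\item If $\mu\ge3$, then $\mu k(\Gamma)\ge3j+h_\Gamma$. The same holds if $\mu=2$ and $\Gamma$ is not the image of the core, since then $j\le2$.
\item Suppose that $\mu=2$ and that the core covers $\Gamma$ with degree $a\in\{1,2\}$. Such cores depend on at most $k(\Gamma)+2a$ parameters, and they account for at least $j+a-2$ of the $x_i$. So $k(\Gamma)\ge2j-4+h_\Gamma$, and therefore $2k(\Gamma)\ge3j-3+h_\Gamma$.
\end{itemize}
Let $r$ be the number of $x_i$ assigned to components of multiplicity one. Let $b$ be the total multiplicity of the rigid components. Adding up,
\begin{equation}\label{count}
k\ge2r+3(N-r)-3+h+b=N+m-3-r+b .
\end{equation}

Now take a general member of a component of the set of limits containing $y$. Its core is not simple. So the $r$ components of multiplicity one, which lie over distinct points $c_i$, are specializations of parts of $r$ distinct tails. Each of these tails has degree at least two.

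A core of degree $k_0$ depends on at most $k_0+2+b$ parameters; the term $b$ allows for covers of a rigid curve. Given the core, the position and the cycle of a tail of degree $k_1$ depend on at most $k_1$ parameters, and on at most $k_1-1$ if $k_1\ge2$. Hence $m\le k+2+b-r$, that is, $r-b\le2g$. With (\ref{count}) this gives $k\ge k+1$, a contradiction.\bo

\begin{prop}\label{bal}
At most one component of $V_{g,\beta}$ is balanced.
\end{prop}
\pf Let $V$ be balanced, and take the map given by Lemma \ref{core}. In a deformation of it with constant cycle, the simple core persists, and the nodes on the core can neither move nor be smoothed. So the stabilization is constant on the connected fibre of the cycle map. Hence the moduli map is a morphism near the corresponding point of the normalization of $V$. (For $g=1$, use the $j$-invariant.)

Curves with $g$ nodes have codimension $g$ in the moduli stack. So $V$ contains a set of dimension at least $k-1$ of cycles with only rational components. By Corollary \ref{zero}, $V$ contains $V_{0,\beta}$.

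The nodes of a general member of $V_{0,\beta}$ can be smoothed independently. So the branches of $V_{g,\beta}$ through it correspond to the sets of $g$ nodes. Consider the space of members of $V_{0,\beta}$ with $g$ marked nodes. Each of its components dominates $X^g$, because the normal bundle has degree $k-2\ge2g-1$. The generic fibre is an open subset of a space of rational curves of degree $k-4g\ge6$ on the blow-up at $n+g$ generic points. It is irreducible by Corollary \ref{zero}. So all the branches lie in one component.\bo

\subsection{Unbalanced Components}

\begin{lem}\label{hur}
If some conic $F'$ satisfies $k-2\beta\cdot F'>6g$, then $V_{g,\beta}$ is irreducible.
\end{lem}
\pf Let $X\to\bP^1$ be the conic bundle. A general member of any component gives a cover $C\to\bP^1$ which is unramified over the singular values. Each fibre over a singular value is divided into two subsets, of sizes determined by $\beta$. The relative tangent bundle has degree $s=k-2\beta\cdot F'>2g-2$ on $C$, so every deformation of the cover lifts. Hence each component dominates the Hurwitz space of simply branched covers with such subsets.

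This space is irreducible. The unmarked Hurwitz space is irreducible \cite{Fu}. Moreover, moving one singular value inside a disc that contains all the branch points and no other singular value permutes its fibre arbitrarily, and fixes the other fibres.

Given the marked cover, the lifts form an open set of the sections of square $s$ of a ruled surface $\bP(\cE)$ over $C$. These correspond to line subbundles $L\subset\cE$ of a fixed degree. If the slopes of $\cE$ differ by at most $2g-2$, then $H^1(L^{-1}\otimes\cE)=0$ for all $L$. The sections then form an open set in a projective bundle over the Jacobian. Otherwise $\cE=L_1\oplus L_2$ with $\deg L_1>\deg L_2$. Then $L=L_2(-D)$ with $D$ effective, and $H^1(L^{-1}\otimes L_1)=0$. The sections form an open set in a vector bundle over a symmetric power of $C$. In both cases they form an irreducible set.\bo

\begin{lem}\label{fol}
Let $\cT\subset\cT_X$ be a line bundle with $\cT\cdot\beta>0$. Then some conic $F'$ satisfies $k-2\beta\cdot F'\ge\cT\cdot\beta$.
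\end{lem}
\pf We may assume that $\beta$ is reduced. Specialize to $Y$ and saturate; this does not decrease $\cT\cdot\beta$. If the resulting foliation is a conic bundle, then $\cT=-K_Y-2F'$ and we are done. Otherwise $\cT\cdot F'\le0$ for all conics. Then $\cT$ is non-positive on $Q$ and on $K_3,\dots,K_8$, which are positive combinations of conics.

For $i\ge9$, push the foliation down to the blow-up at $i$ points. There its tangent bundle maps non-trivially to the tangent or to the normal bundle of $E$. So $\cT\cdot K_i\le0$.

Therefore $\cT\cdot H>0$, and the foliation is the pencil of lines through a point that is not blown up. Then $\cT\cdot\beta=k-2d\le k-2\beta\cdot F$.\bo

\begin{lem}\label{one}
A curve of geometric genus one on $X$ has non-negative degree.
\end{lem}
\pf Suppose that the degree is negative. The $j$-invariant of the curve is a rational function on a normal finite cover of $U$. Every limit over $B$ must contain $E$, and the cubic $E$ was arbitrary. So $j$ is not constant. Its poles give a divisor in $U$ over which there are unions of rational curves of negative degree. This divisor is disjoint from $B$.

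On the other hand, ${\rm Pic}(U)$ is generated by the hyperplane classes of the $n$ factors and by the diagonals. Their restrictions to $B$ correspond to the independent quadratic forms $3v_i^2$ and $(v_i-v_l)^2$. So every non-zero effective divisor meets $B$.\bo

\begin{prop}\label{unbal}
Suppose that $V$ is not balanced. Then either $V=V_{g,\beta}$, or $n\ge10$ and $V$ is exceptional.
\end{prop}
\pf There is a unique line subbundle $L\subset f^*\cT_X$ of degree at least $k-6g\ge6g+6$. It defines a map from the universal curve to $\bP(\cT_X)$. The derivative of this map along the fibres of the evaluation map is a homomorphism
$$\ker\bigl(H^0(N_f)\otimes\mathcal O_C\to N_f\bigr)\longrightarrow L^{-1}\otimes(f^*\cT_X/L).$$
Since $\deg N_f\ge2g$, the source is semistable of slope at least $-2$ (\cite{Bu}, Theorem 1.2). The target has degree at most $-6$. So the derivative vanishes, and the image of the universal curve is a surface.

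Let $h:\tilde X\to X$ be the minimal resolution of the normalization of $X$ in the function field of this surface, with ramification divisor $\Theta$. The curves lift to curves $C'$ moving in $k+g-1$ dimensions. So $\Theta\cdot C'=0$ and $C'^2>0$. The tautological foliation on $\tilde X$ restricts to $L$ on $C'$. If $\Theta=0$, then $\tilde X=X$, and Lemmas \ref{fol} and \ref{hur} show that $V=V_{g,\beta}$.

If $\Theta\ne0$, choose a component $\Gamma$ with $\Theta\cdot\Gamma<0$. We also have $\Gamma^2<0$. By adjunction,
$$k(h_*\Gamma)=\Theta\cdot\Gamma+\Gamma^2+2-2p_a(\Gamma)\le-2p_a(\Gamma).$$
By minimality $\Gamma$ is not contracted. So it is not rational, and its image has negative degree. This forces $n\ge10$, and by Lemma \ref{one} the geometric genus of $\Gamma$ is at least two.

A foliation whose tangent bundle has positive degree on a general member of a covering family of curves avoiding its singularities has rational leaves \cite{BM}. So a blow-up of $\tilde X$ is ruled by the leaves over a curve $\Delta$, and both $C'$ and $\Gamma$ dominate $\Delta$. It remains to show that $\Gamma$ is a section.

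The deformations of $C'$ that preserve the map $C\to\Delta$ have dimension $h^0(L)\ge2$, and they avoid $\Gamma$. Suppose that $\Gamma$ is not a section. After a finite base change it gives two sections. Let $t$ be a function whose divisor is their difference plus a vertical divisor. The restrictions of $t$ to the deformations of $C'$ all have the same divisor, so they are proportional. Then the deformations have dimension at most one, a contradiction.\bo

\section{Conclusion}

\subsection{The Main Theorem}

\begin{thm}\label{main}
Let $X$ be the blow-up of $\bP^2$ at $n$ very general points, and let $-K_X\cdot\beta\ge12g+6$. Then $V_{g,\beta}$ has at most one component which is not exceptional. If $g\le1$ or $n\le9$, then $V_{g,\beta}$ is irreducible or empty.
\end{thm}
\pf For $g=0$ this is Corollary \ref{zero}. For $g\ge1$ combine Propositions \ref{bal} and \ref{unbal}. A curve of genus one cannot cover a curve of genus at least two.\bo

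\begin{cor}
Let $m_1,\dots,m_n$ be positive integers with $\sum m_i\le3d-6$. Consider the integral rational plane curves of degree $d$, together with distinct points $p_1,\dots,p_n$ at which they have multiplicities $m_1,\dots,m_n$. The variety that they form is irreducible or empty.
\end{cor}
\pf Whatever the position of the points, a general member of each family is free on the blow-up, so it deforms with the points. Hence every component dominates $(\bP^2)^n$, and Corollary \ref{zero} applies.\bo

\subsection{Rational Elliptic Surfaces}

No lower bound on the degree can replace the hypothesis on the position of the points.

\begin{prop}\label{ell}
Let $X'$ be the blow-up of the base points of a general pencil of cubics. For every $k\ge2$ there is a class $\lambda$ of degree $k$ on $X'$ such that $V_{0,\lambda}$ is reducible.
\end{prop}
\pf Take $E_9$ as the zero section. Choose a class $\beta$ of degree $k$ with $m_1=1$, with $m_3,m_4\in\{0,1\}$, and with all other multiplicities zero. Let $\beta'$ be obtained by exchanging $E_1$ and $E_2$. Let $C$ and $C'$ be general rational curves in these classes. Adding up their points in each fibre gives sections $P$ and $P'$. The difference $s=P-P'$ is a root of the Mordell--Weil lattice, so it is not divisible by $k$.

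Let $[k]$ denote fibrewise multiplication by $k$. The curves $[k]C$ and $[k]C'+s$ move in $k-1$ dimensions. So they are birational to $C$ and $C'$, and they fill components of Severi varieties of degree $k$. Both have sum $kP$. They have the same self-intersection, by the symmetry between the first two points. Since all fibres of $X'$ are irreducible, they have the same class $\lambda$.

Suppose that the two components coincide. Then we can identify the function fields of suitable general $C$ and $C'$ over that of the base, so that the tautological points of the generic fibre satisfy $k(x-x')=s$. The field of definition of $x-x'$ is unramified away from the singular fibres. It is contained in the function field of $C$, which is unramified over the singular fibres by (D1). So $x-x'$ is a section, and $s$ is divisible by $k$. This is a contradiction.\bo

\end{document}
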